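\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\calR}{\mathcal R}
\newcommand{\calT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title{Locally Smoothable Alexandrov Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Alexandrov space is smoothable if it is a limit of Riemannian manifolds of the same dimension with a common lower curvature bound. We show that this is not a local property. In every dimension $n\geq 8$ we construct a non-negatively curved space which is not smoothable, although its double cover is. Furthermore, every closed manifold of dimension at least $8$ carries an Alexandrov metric which can be smoothed near each point, but not globally. The examples come from positively curved quotients of $S^6\times S^3$, one of which has an exotic isometry.
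\end{abstract}
\maketitle

\section{Introduction}

A basic problem in the study of lower curvature bounds is to decide which singular spaces can be approximated by Riemannian manifolds. Every Gromov--Hausdorff limit of closed $n$-manifolds with $\sec\geq -C$ and bounded diameter is an Alexandrov space. Quotients by compact groups of isometries, such as the orbifold biquotients and the Alexandrov space studied in \cite{Yer}, are limits of manifolds of larger dimension. The smoothing problem asks which Alexandrov spaces are limits of manifolds of the \emph{same} dimension, with an arbitrary common lower curvature bound (see \cite{Pet} for an overview). We call these spaces \emph{smoothable}.

Recall that by Perelman's stability theorem \cite{KStab}, a smoothable space is homeomorphic to a smooth manifold. This excludes, for example, the collapsed limits recently constructed by Ge and Qian \cite{GQ}. Kapovitch \cite{KReg} found a further obstruction: the spaces of directions of a smoothable space are again smoothable, and are homeomorphic to spheres. His obstruction is local, since it already appears in the tangent cones. It is thus natural to ask whether a space must be smoothable if it is homeomorphic to a smooth manifold and can be smoothed near each of its points. We show that this fails, even in non-negative curvature.

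\begin{mthm}\label{ThmNonneg}
For every $n\geq8$ there is a compact $n$-dimensional Alexandrov space $X$ of non-negative curvature such that

\begin{enumerate}
\item $X$ is homeomorphic to a smooth manifold.
\item A double cover of $X$ is a limit of closed $n$-manifolds with $\sec\geq0$.
\item $X$ is not a limit of $n$-manifolds with any common lower bound on sectional curvature.
\end{enumerate}
\end{mthm}

In particular, $X$ is locally isometric to a smoothable space, and no local condition can characterize smoothability. These examples have infinite fundamental group. If we allow some negative curvature, the same phenomenon occurs in every topological type, including that of a sphere.

\begin{mthm}\label{ThmAll}
Every closed connected smooth manifold of dimension $n\geq8$ is homeomorphic to an Alexandrov space which is locally smoothable, but not smoothable. This space is a smooth Riemannian manifold outside two disjoint tori of codimension $7$.
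\end{mthm}

In both theorems, the space looks like a cone over a positively curved $6$-sphere in the directions normal to the singular set. Each of these cones can be smoothed, but the smoothings cannot be made to match after going around a circle in the singular set. The metrics on $S^6$ are provided by the next result, in which $\Theta_7\cong\bbZ_{28}$ is the group of homotopy $7$-spheres.

\begin{mthm}\label{ThmPath}
There are a diffeomorphism $\phi$ of $S^6$ representing a generator of $\Theta_7$, an element $R\in O(7)$ with $R^2=1$ and $\det R=-1$, and a smooth path $g_s$, $s\in[0,1]$, of positively curved metrics on $S^6$, such that

\begin{enumerate}
\item $g_0$ can be joined to a round metric through positively curved metrics.
\item $g_1=\phi^*g_0$, and $\phi$ is the identity on a non-empty open set.
\item $\tau=R\circ\phi$ is an involution, and an isometry of $g_{1/2}$.
\end{enumerate}
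\end{mthm}

We will see that no conjugate of the isometry $\tau$ extends to a diffeomorphism of $D^7$. As a consequence, symmetries cannot always be preserved while smoothing.

\begin{mcor}\label{CorEquiv}
There is a limit $Y$ of non-negatively curved metrics on $S^7$, with an isometric involution $\tau$, such that $(Y,\tau)$ is not an equivariant limit of closed $7$-manifolds with isometric involutions and a common lower curvature bound.
\end{mcor}

The metrics in Theorem \ref{ThmPath} are built with the method that He, Liu and Yau \cite{HLY} introduced to put positive curvature on exotic $7$-spheres (see also \cite{DHZ}, \cite{GG}). The two curvature estimates in section \ref{SecPath} are versions of their estimates on the southern and northern disks. We apply them one dimension lower, to a family of connections on a trivial bundle, and the isometry $\tau$ appears at the midpoint of this family. Involutions of this form go back to Abresch, Dur\'an, P\"uttmann and Rigas \cite{ADPR}. In section \ref{SecSmooth} we change the cross section of a cone slowly on a logarithmic scale, an idea used for Ricci curvature by Perelman \cite{Per} and by Colding and Naber \cite{CN}.

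We point out that these results give no new manifold with positive curvature. They also do not settle whether every Alexandrov space is a limit when collapsing is allowed (see \cite{KColl}).

\section{Preliminaries}\label{SecPrelim}

All Alexandrov spaces are compact and have curvature bounded below. An $n$-dimensional space $X$ is \emph{smoothable} if there are a constant $C$ and closed Riemannian $n$-manifolds $M_i$ with $\sec\geq-C$ which converge to $X$. It is \emph{locally smoothable} if each point has a neighborhood isometric to an open subset of a smoothable space. Recall that a compact length space which has curvature bounded below near each point is an Alexandrov space \cite{BGP}.

The first part of the following theorem is Perelman's stability theorem \cite{KStab}. The second is the local form of Yamaguchi's fibration theorem in the case of equal dimensions (see \cite{Yam}, \cite{KMS}).

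\begin{thm}\label{ThmStab}
Let $M_i$ be closed $n$-manifolds with $\sec\geq-C$ converging to an $n$-dimensional space $X$, and fix Gromov--Hausdorff approximations $X\to M_i$. For large $i$,

\begin{enumerate}
\item there are homeomorphisms $h_i:X\to M_i$;
\item if $K$ is a compact subset of an open set on which $X$ is a smooth Riemannian manifold, there are smooth embeddings $e_i$ of a neighborhood of $K$ into $M_i$.
\end{enumerate}
Both can be chosen so that their uniform distance to the given approximations tends to $0$.
\end{thm}

We also use the fibering theorem of Farrell \cite{Far} (see \cite{Sie} for manifolds with boundary). Its obstruction vanishes in the following case, since the Whitehead group of $\bbZ^k$ is trivial \cite{BHS}.

\begin{thm}[Farrell]\label{ThmFarrell}
Let $W$ be a compact connected smooth manifold of dimension at least $6$, with free abelian fundamental group. Let $W\to S^1$ be a map which is onto on $\pi_1$ and restricts to a smooth fiber bundle on $\partial W$. If the induced infinite cyclic cover of $W$ is homotopy equivalent to a finite complex, then the map is homotopic, relative to $\partial W$, to a smooth fiber bundle.
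\end{thm}

For a homeomorphism $\mu$ of a space $N$, we denote the mapping torus by
\[
\calT(\mu)=(\bbR\times N)/\big((s+1,x)\sim(s,\mu(x))\big).
\]

Recall that $\mu\mapsto[\mu]=D^7\cup_\mu D^7$ is a homomorphism from $\Diff^+(S^6)$ onto $\Theta_7\cong\bbZ_{28}$, whose kernel consists of the diffeomorphisms that extend over $D^7$ \cite{KM}. If $R\in O(7)$ reverses orientation, then $[R\mu R^{-1}]=-[\mu]$.

Let $G=S^3$ be the group of unit quaternions with its metric of curvature $1$. It acts on $S^6\subset\im\bbH\oplus\bbH$ by conjugation, which we write as $x\mapsto g\cdot x$. The fixed points $(0,\pm1)$ will be called the north and south poles. A smooth map $\theta:S^6\to G$ is \emph{equivariant} if $\theta(g\cdot x)=g\theta(x)g^{-1}$. For such a map, let
\[
\phi_\theta(x)=\theta(x)^{-1}\cdot x.
\]
Since $\theta\circ\phi_\theta=\theta$, this is a diffeomorphism, with inverse $x\mapsto\theta(x)\cdot x$. An equivariant homotopy of $\theta$ therefore induces an isotopy of $\phi_\theta$.

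\begin{thm}[Dur\'an, P\"uttmann and Rigas {\cite[Theorem 1 and \S4]{DPR}}]\label{ThmDPR}
The formula
\[
b(p,w)=\frac{w}{|w|}\,e^{\pi p}\,\frac{\bar w}{|w|}
\]
extends to a smooth equivariant map $b:S^6\to G$, and $[\phi_b]$ generates $\Theta_7$.
\end{thm}

Finally, $\calR$ denotes the curvature tensor viewed as a symmetric form on bivectors, so that $\calR(w,w)$ is the sectional curvature if $w$ is decomposable and $|w|=1$.

\section{Proof of Theorem \ref{ThmPath}}\label{SecPath}

Let $R(p,w)=(-p,w)$. This map commutes with $G$, fixes both poles, and satisfies $b\circ R=b^{-1}$. Choose a smooth map $\kappa:S^6\to S^6$ which only changes the distance to the south pole, is the identity near that pole, and sends all points at distance at least $\pi/5$ from it to the north pole. Define
\[
\theta=b\circ\kappa,\qquad \phi=\phi_\theta.
\]
Since $\kappa$ is equivariantly homotopic to the identity, $[\phi]$ generates $\Theta_7$. Since $b=1$ at the poles, $\phi$ is the identity outside the cap $D$ of radius $\pi/4$ about the south pole. Furthermore, $\theta\circ R=\theta^{-1}$. Hence $R\phi R=\phi^{-1}$, and $\tau=R\circ\phi$ is an involution.

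\subsection{The quotient metrics}

Let $g_B$ be a metric and $r$ a positive function on $S^6$, both invariant under the group $O(6)$ which fixes the poles. Let $A$ be an $\im\bbH$-valued $1$-form with $g^*A=\Ad(g)A$ for all $g\in G$. On $P=S^6\times G$ consider the metric
\begin{equation}\label{EqP}
g_B+r^2\,|dv\,v^{-1}+A|^2,\qquad (x,v)\in P.
\end{equation}
The action $g\star(x,v)=(g\cdot x,gv)$ is free and isometric. We identify the quotient with $S^6$ via $(x,v)\mapsto v^{-1}\cdot x$, and call the quotient metric $g_A$. We let
\[
\alpha=\theta^{-1}d\theta,\qquad g_s=g_{s\alpha},\qquad s\in[0,1].
\]

\begin{lem}\label{LemGauge}
For every choice of $g_B$ and $r$, we have $g_1=\phi^*g_0$ and $g_{1-s}=\tau^*g_s$.
\end{lem}

\begin{proof}
The map $F(x,v)=(x,\theta(x)v)$ commutes with the $\star$-action and induces $\phi$ on the quotient. Since
\[
F^*(dv\,v^{-1}+A)=\Ad(\theta)\big(dv\,v^{-1}+\alpha+\Ad(\theta^{-1})A\big),
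\]
we get $\phi^*g_A=g_{\alpha+\Ad(\theta^{-1})A}$. Taking $A=0$ proves the first claim. Next, observe that $R^*g_A=g_{R^*A}$ and $R^*\alpha=-\Ad(\theta)\alpha$. Therefore,
\[
\tau^*g_s=\phi^*g_{-s\Ad(\theta)\alpha}=g_{(1-s)\alpha}.\qedhere
\]
\end{proof}

It remains to choose $g_B$ and $r$ so that the curvature is positive. We will take $g_B$ to be the unit round metric on $D$, and
\[
r=\eps e^{\eps^2u}
\]
for a function $u\geq0$. By O'Neill's formula, it is enough to show that the planes orthogonal to the $\star$-orbits have positive curvature in $P$.

\subsection{Curvature over the cap}

\begin{lem}\label{LemCap}
There is a constant $\Lambda_0>0$ with the following property. If $\Hess u\leq-\Lambda_0g_B$ on $D$, and $\eps$ is sufficiently small depending on $u$, then the metrics \eqref{EqP} with $A=s\alpha$, $s\in[0,1]$, have positive curvature on $D\times G$.
\end{lem}

\begin{proof}
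The form $\omega=v^{-1}dv+\Ad(v^{-1})A$ is a principal connection for the right action of $G$. Write its curvature as $\Omega^a=\frac12\Omega^a_{ij}e^i\wedge e^j$, where $e^i$ is an orthonormal coframe on $D$ with connection forms $\gamma^i_j$. Let $e^a=r\omega^a$, let $d\log r=h_ie^i$, and let $c^a_{bc}$ be the structure constants of $G$. The Levi-Civita connection of $P$ in the coframe $e^i,e^a$ is
\[
\Gamma^i_j=\gamma^i_j-\tfrac r2\Omega^a_{ij}e^a,\qquad
\Gamma^a_i=h_ie^a+\tfrac r2\Omega^a_{ij}e^j,\qquad
\Gamma^a_b=\tfrac12c^a_{cb}\omega^c.
\]
The second structure equation gives the curvature forms
\begin{align*}
\Theta^a_i={}&-r^{-1}(\Hess r)_{ik}\,e^a\wedge e^k-\tfrac14c^a_{cb}\Omega^b_{ij}\,e^c\wedge e^j+O(r^2)\,e^b\wedge e^k\\
&+O\big(r(1+|h|)\big)\,e^j\wedge e^k+O(r|h|)\,e^b\wedge e^c,\\
\Theta^a_b={}&r^{-2}e^a\wedge e^b+\tfrac12c^a_{cb}\Omega^c+O(r^2+|h|^2).
\end{align*}
The remaining components, with four indices from the base, differ from those of $g_B$ by $O(r^2)$. The implied constants depend only on bounds for $\Omega$ and its covariant derivative, so they are uniform in $s$ and independent of $u$.

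Split a decomposable bivector as $w=w_h+w_m+w_v$, with two, one and no indices from the base. The second term in $\Theta^a_i$ contributes a multiple of $c^a_{cb}\Omega^b_{ij}w^{ai}w^{cj}$ to $\calR(w,w)$. Its coefficient is skew in $i,j$, and the Pl\"ucker relation says
\[
w^{ai}w^{cj}-w^{aj}w^{ci}=w^{ac}w^{ij}.
\]
Hence this contribution is $O(|w_h||w_v|)$.

We have $h=\eps^2du$ and $r^{-1}\Hess r=\eps^2\Hess u+\eps^4du^2$. So there is a constant $C$, independent of $u$, such that for small $\eps$
\begin{align*}
\calR(w,w)\geq{}&\tfrac34|w_h|^2+(\Lambda_0-C)\eps^2|w_m|^2+\tfrac12\eps^{-2}|w_v|^2\\
&-C\eps|w_h||w_m|-C|w_h||w_v|-\eps^2|w_m||w_v|.
\end{align*}
The three cross terms add up to at most
\[
\tfrac12|w_h|^2+(C^2+1)\eps^2|w_m|^2+(C^2+\eps^2)|w_v|^2.
\]
Thus $\Lambda_0=C^2+C+2$ works.
\end{proof}

\subsection{Curvature where $A$ vanishes}

Write $g_B=dt^2+f(t)^2g_{S^5}$ with $t\in[0,\ell]$, where $t=0$ is the north pole. We use $x_+=\max(x,0)$.

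\begin{lem}\label{LemHorn}
Suppose that $g_B$ has positive curvature, $u'\geq0$, and
\begin{equation}\label{EqHorn}
-\frac{f''}{f}>4f^2(u'')_+\quad\text{on }[0,\ell],\qquad 1-f'^2>8f^3(f')_+u'\quad\text{on }(0,\ell).
\end{equation}
Then for small $\eps$, the metric $g_A$ has positive curvature on any open invariant set where $A=0$. The same $\eps$ works if $u$ is replaced by $\nu u$ with $\nu\in[0,1]$.
\end{lem}

\begin{proof}
Over the poles, the planes orthogonal to the $\star$-orbits are tangent to the totally geodesic factor $S^6$, and there is nothing to prove. Elsewhere \eqref{EqP} is a doubly warped product. Let $X,Y$ denote vectors tangent to $S^5$, and $U,V$ vectors tangent to $G$. The curvature operator is diagonal, with eigenvalues
\[
-\frac{f''}{f},\qquad\frac{1-f'^2}{f^2},\qquad-\frac{r''}{r},\qquad-\frac{f'r'}{fr},\qquad\frac{1-r'^2}{r^2}
\]
on $\partial_t\wedge X$, $X\wedge Y$, $\partial_t\wedge U$, $X\wedge U$ and $U\wedge V$ respectively. The last one is positive for small $\eps$.

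The Killing field of $\xi\in\im\bbH$ has $g_B$-length at most $2f|\xi|$. Hence the vectors orthogonal to the $\star$-orbit have the form $a\partial_t+X+LX$, for a linear map $L$ with $\|L\|\leq2f/r$. A plane of such vectors has a basis $a\partial_t+X+LX$, $Y+LY$ with $X\perp Y$, $Y\neq0$ and $(a,X)\neq0$. Observe that
\[
|X\wedge LY-Y\wedge LX|^2\leq2\|L\|^2|X|^2|Y|^2,
\]
and that $r''/r^3\leq(u'')_++\eps^2u'^2$ and $0\leq r'/r^3\leq u'$. Therefore, the unnormalized curvature of this plane is at least
\[
\Big(-\frac{f''}{f}-4f^2\big((u'')_++\eps^2u'^2\big)\Big)a^2|Y|^2
+\Big(\frac{1-f'^2}{f^2}-8f(f')_+u'\Big)|X|^2|Y|^2.
\]
Both coefficients are positive for small $\eps$, and they do not decrease when $u$ is replaced by $\nu u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPath}]
Let $\Lambda=2\Lambda_0$. Choose $\eta,\delta\in(0,\frac12)$ with $8\Lambda\eta^3<1$ and $16\Lambda\delta<1$.

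Choose a smooth function $m:[0,1]\to[0,1]$ with $m'<0$ on $(0,1]$, such that $m(y)=1-y^2/\eta^2$ for $y\leq\eta\sqrt{1-\delta^2}$, and $m(y)=1-y^2$ near $y=1$. Solve $f'=\sqrt{m(f)}$, $f(0)=0$, up to the time $t_*$ at which $f=1$. Continue $f$ by $\cos(t-t_*)$ up to $\ell=t_*+\pi/2$. The resulting metric $g_B$ is smooth and positively curved, and it contains a unit hemisphere around the south pole. We regard it as an $O(6)$-invariant metric on $S^6$ which is standard on that hemisphere. Note that
\[
f=\eta\sin(t/\eta)\ \text{ on }[0,t_1],\qquad 0\leq f'\leq\delta\ \text{ on }[t_1,t_*],
\]
where $t_1=\eta\arccos\delta>\eta$.

Let $u(0)=0$ and $u'=\Lambda\zeta$, where $\zeta:[0,\ell]\to[0,1]$ is chosen as follows. It vanishes near $0$ and increases to $1$ on $[0,\eta]$, with $\zeta'\leq2/\eta$. It is non-increasing on $[\eta,\ell]$, and it equals $\sin(\ell-t)$ on $D$. Then $\Hess u=-\Lambda\cos(\ell-t)g_B\leq-\Lambda_0g_B$ on $D$.

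We now check \eqref{EqHorn}. On $[0,\eta]$ we have $-f''/f=\eta^{-2}>8\Lambda\eta\geq4f^2u''$, and elsewhere $u''\leq0$. This gives the first inequality. For the second, we have
\[
1-f'^2=f^2/\eta^2>8\Lambda f^3\ \text{ on }(0,t_1],\qquad
1-f'^2>\tfrac12>8\Lambda\delta\ \text{ on }[t_1,t_*],
\]
while $-1<f'\leq0$ on $[t_*,\ell)$.

Since $\alpha$ is supported in the interior of $D$, Lemmas \ref{LemCap} and \ref{LemHorn} show that for small $\eps$ all $g_s$ have positive curvature. Parts (2) and (3) follow from Lemma \ref{LemGauge}.

To prove (1), we keep $A=0$. First replace $u$ by $\nu u$ and let $\nu$ decrease to $0$, which preserves positive curvature by Lemma \ref{LemHorn}. Now $r$ is constant, and the quotient is a Cheeger deformation of $g_B$. Letting $r\to\infty$ joins it to $g_B$ through positively curved metrics. Finally, rescale so that $\ell=\pi$, and deform $f$ linearly to $\sin t$. This preserves $-f''/f>0$, and hence positive curvature.
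\end{proof}

\section{Smoothing the Singular Set}\label{SecSmooth}

We reparametrize the path $g_s$ so that it is constant near its ends, keeping $s=\frac12$ fixed. We then extend it to all $s\in\bbR$ by
\[
g_{s+1}=\phi^*g_s.
\]
Let $\gamma_s$, $s\in[-1,3]$, be a smooth path of positively curved metrics such that $\gamma_{-1}$ has constant curvature $1$ and $\gamma_s=g_s$ for $s\geq0$. Choose a smooth function $\beta:\bbR/6\bbZ\to[-1,3]$ with $\beta(s)=s$ for $s\in[0,2]$, and let
\[
h_{s,z}=\gamma_{-1+z(\beta(s)+1)},\qquad (s,z)\in\bbR/6\bbZ\times[0,1].
\]
This family contracts the loop $h_{s,1}=\gamma_{\beta(s)}$ to the round metric $h_{s,0}$. By compactness, all $h_{s,z}$ have $\sec\geq k$ for some $k>0$.

Given functions $a,f,z$ of $t$, we consider the metrics
\begin{equation}\label{EqRidge}
dt^2+a(t)^2ds^2+f(t)^2h_{s,z(t)}.
\end{equation}
From now on, $f$ no longer refers to the function in section \ref{SecPath}. We write $p=f'/f$ and $q=-f''/f$.

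\begin{lem}\label{LemRidge}
There are constants $\sigma,c_0\in(0,\frac12)$ and $C_0$ with the following property. Suppose that on some interval
\[
0<f\leq1,\qquad0\leq f'\leq c_0,\qquad f''\leq-1,
\]
and that at each point either $z'=z''=0$, or
\begin{equation}\label{EqSlow}
|z'|\leq\sigma p,\qquad|z''|\leq\sigma p^2,\qquad p^2\leq2q.
\end{equation}
Then the following hold.

\begin{enumerate}
\item For each fixed $s$, the metric $dt^2+f^2h_{s,z(t)}$ has positive curvature.
\item If $a'=-1$ and $\frac12\leq a\leq1$, then \eqref{EqRidge} has $\sec\geq-C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Throughout, $C$ denotes constants depending only on the family $h_{s,z}$. We begin with (2). Let $e_1=\partial_t$ and $e_2=a^{-1}\partial_s$. The surfaces tangent to $e_1,e_2$ are totally geodesic, and they are flat since $a''=0$. The shape operators $S_iU=\nabla_Ue_i$ of the $6$-spheres are
\[
S_1=p\,\mathrm{Id}+z'B_z,\qquad S_2=a^{-1}B_s,
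\]
where $B_z=\frac12h^{-1}\partial_zh$ and $B_s=\frac12h^{-1}\partial_sh$. For $U$ tangent to $S^6$ we have
\[
R(U,e_i)e_j=M_{ij}U,\qquad M_{ij}=S_{\nabla_{e_i}e_j}-e_i(S_j)-S_iS_j,
\]
where $e_i(S_j)$ is the derivative in the product coordinates. Since $\nabla_{e_1}e_j=0$ and $\nabla_{e_2}e_2=a^{-1}e_1$, this gives
\begin{align*}
M_{11}&=q\,\mathrm{Id}-(2pz'+z'')B_z-z'^2(\partial_zB_z+B_z^2),\\
M_{22}&=a^{-1}S_1-a^{-2}(\partial_sB_s+B_s^2),\\
M_{12}&=-\partial_t(a^{-1}B_s)-S_1S_2,
\end{align*}
and $M_{21}$ is the adjoint of $M_{12}$. For small $\sigma$, it follows that
\[
M_{11}\geq\tfrac12q,\qquad M_{22}\geq\tfrac12p-C,\qquad\|M_{12}\|\leq C(p+1).
\]

The other components are estimated as follows, for unit vectors $U,V,W$ tangent to $S^6$. We use that $p\leq c_0/f$ and $1\leq 1/f$.
\begin{itemize}
\item By the first Bianchi identity, $|\calR(e_1\wedge e_2,U\wedge V)|\leq C(p+1)\leq 2C/f$.
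\item By the Codazzi equation, $|\calR(e_1\wedge W,U\wedge V)|\leq C|z'|/f$ and $|\calR(e_2\wedge W,U\wedge V)|\leq C/f$.
\item By the Gauss equation, $\sec(U,V)\geq k/f^2-C(p^2+1)\geq k/(2f^2)-C$, if $c_0$ is small.
\end{itemize}

Write a unit decomposable bivector as $w=w_0\,e_1\wedge e_2+e_1\wedge U_1+e_2\wedge U_2+w_v$. Its component $w_v$ along $S^6$ is again decomposable, so
\begin{align*}
\calR(w,w)\geq{}&\frac q2|U_1|^2+\frac p2|U_2|^2+\frac{k}{2f^2}|w_v|^2-C\\
&-Cp|U_1||U_2|-\frac{C|z'|}{f}|U_1||w_v|-\frac Cf\big(|U_2|+|w_0|\big)|w_v|.
\end{align*}
Observe that $p/q=-f'/f''\leq c_0$ and $z'^2\leq2\sigma^2q$. Hence the three cross terms are bounded, respectively, by
\[
\frac q8|U_1|^2+2C^2c_0\,p|U_2|^2,\qquad
\frac{4C^2\sigma^2}{k}\,q|U_1|^2+\frac{k}{8f^2}|w_v|^2,\qquad
\frac{k}{8f^2}|w_v|^2+\frac{8C^2}{k}.
\]
For small $c_0$ and $\sigma$, everything except the constants is absorbed by the positive terms. This proves (2).

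In (1) there is no direction $e_2$, and all terms involving $S_2$ disappear, including the additive constants. The same estimates give $\calR(w,w)\geq\frac14q|U_1|^2+\frac14kf^{-2}|w_v|^2>0$.
\end{proof}

Choose $T>1$ large enough that there is a smooth function $Z:[0,\infty)\to[0,1]$ with $Z=0$ on $[0,1]$, $Z=1$ on $[T,\infty)$, and
\[
|yZ'(y)|\leq\sigma/4,\qquad|y^2Z''(y)|\leq\sigma/8.
\]
For instance, one can take a fixed cutoff function of $\log y/\log T$. Fix $0<c<c_0/(2\sqrt T)$. Let $\chi$ be a smooth non-decreasing function with $\chi(t)\leq t$, which equals $t$ for $t\leq c/2$ and is constant for $t\geq3c/4$. Define
\[
f_0(t)=ct-\tfrac12t^2,\qquad a_0(t)=1-\chi(t)\qquad\text{on }[0,c],
\]
and extend both to $[0,2c]$ by reflection about $t=c$.

\begin{prop}\label{PropSmooth}
Let $Y$ and $\hat Y$ be the metric completions of
\begin{gather*}
\big((0,2c)\times S^6,\ dt^2+f_0^2\,g_{1/2}\big)\qquad\text{and}\\
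\big((0,2c)\times\bbR/6\bbZ\times S^6,\ dt^2+a_0^2\,ds^2+f_0^2\,\gamma_{\beta(s)}\big).
\end{gather*}
Then $Y$ is a limit of non-negatively curved metrics on $S^7$, and $\hat Y$ is smoothable.
\end{prop}

\begin{proof}
Choose smooth functions $F,\psi,\rho$ on $[0,\infty)$ as follows.
\begin{itemize}
\item $F$ is concave, $F(y)=y$ near $0$, $F(y)=c_0\sqrt y$ on $[1,T]$, and $F'=c$ on $[T+1,\infty)$.
\item $\psi$ is convex, vanishes near $0$, and has $\psi''=1$ on $[1,\infty)$.
\item $\rho$ is convex, vanishes near $0$, and has $\rho'=1$ on $[1,\infty)$.
\end{itemize}
The function $F$ exists because $c_0<1$ and $c<c_0/(2\sqrt T)$. For small $\lambda>0$, let
\[
f_\lambda(t)=\lambda F(t/\lambda)-\lambda^2\psi(t/\lambda),\qquad
a_\lambda(t)=1-\lambda\rho\big(\chi(t)/\lambda\big),\qquad
z_\lambda(t)=Z(t/\lambda).
\]
For $t\geq\lambda(T+1)$, the function $f_\lambda$ is a quadratic polynomial whose coefficients converge to those of $f_0$. It has its maximum at a point $t_\lambda\to c$. We use these functions in \eqref{EqRidge} on $[0,t_\lambda]$, and reflect about $t_\lambda$. Near $t=0$ the metric is the product of a circle and a flat disk. So we obtain a smooth metric on $S^1\times S^7$, which we denote by $\hat Y_\lambda$. Its slice $s=\frac12$ is a smooth $7$-sphere $Y_\lambda$.

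We estimate the curvature on $[0,t_\lambda]$. On $[0,\lambda]$ the metric is a doubly warped product with a round $S^6$. There $a_\lambda$ and $f_\lambda$ are concave, $a_\lambda'\leq0$, and $0\leq f_\lambda'\leq1$. So both $\hat Y_\lambda$ and $Y_\lambda$ have $\sec\geq0$ in this region.

On $[\lambda,t_\lambda]$ we have $0<f_\lambda\leq1$, $0\leq f_\lambda'\leq c_0$ and $f_\lambda''\leq-1$. The function $z_\lambda$ varies only for $y=t/\lambda\in[1,T]$. Uniformly on this interval,
\[
\lambda p\to\frac1{2y},\qquad\lambda^2q\to\frac1{4y^2}\qquad\text{as }\lambda\to0.
\]
Thus \eqref{EqSlow} holds for small $\lambda$. By Lemma \ref{LemRidge}, $Y_\lambda$ has $\sec\geq0$ everywhere, and $\hat Y_\lambda$ has $\sec\geq-C_0$ for $t\leq c/2$. On $[c/2,t_\lambda]$ the metrics converge smoothly, so their curvature is bounded there as well.

It remains to identify the limits. For $\eta>0$, let $K_\eta=\{\eta\leq t\leq2t_\lambda-\eta\}$. This set is $\eta$-dense, and the $6$-spheres in its boundary have diameter at most $C\eta$. Suppose a curve with endpoints in $K_\eta$ leaves $K_\eta$. Between its first exit and its last return, hold the $S^6$ coordinate constant and replace $t$ by the nearest value in $[\eta,2t_\lambda-\eta]$. This does not increase length, because $a_\lambda$ is non-increasing on $[0,t_\lambda]$. Then correct the $S^6$ coordinate within $\partial K_\eta$, at a cost of at most $C\eta$.

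Hence the intrinsic and ambient distances on $K_\eta$ differ by at most $C\eta$. The same is true in $\hat Y$. Since the metrics on $K_\eta$ converge smoothly as $\lambda\to0$, we conclude that $\hat Y_\lambda\to\hat Y$. The same argument shows that $Y_\lambda\to Y$.
\end{proof}

\section{The Obstruction}\label{SecObs}

For a diffeomorphism $\mu$ of $S^6$, let $C\mu$ be the induced homeomorphism of the closed cone over $S^6$, and let $t$ be the radial coordinate of the cone. The space $\calT(C\mu)\times T^{j-1}$ deformation retracts onto the torus $T^j=\{t=0\}$. The complement of this torus has a natural smooth structure, as the product of an interval with
\[
H=\calT(\mu)\times T^{j-1}.
\]

\begin{prop}\label{PropObs}
Let $X$ be an Alexandrov space of dimension $7+j$, where $j\geq1$. Suppose that a torus in $X$ has a neighborhood $\calT(C\mu)\times T^{j-1}$, and that the metric is smooth and Riemannian on $\{t>0\}$. If $X$ is smoothable, then some conjugate of $\mu$ in $\Diff(S^6)$ extends to a diffeomorphism of $D^7$.
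\end{prop}

\begin{proof}
Let $M_i\to X$ be a smoothing. We first show that $H$ bounds a smooth manifold homotopy equivalent to $T^j$.

Rescale $t$ so that it ranges over $[0,10]$, and let $D_y=\{t\leq y\}$ and $K=H\times[1,9]$. With the maps from Theorem \ref{ThmStab}, define
\[
J=h_i^{-1}\circ e_i:K\to X.
\]
For large $i$, this topological embedding is homotopic to the inclusion through maps which change $t$ by less than $\frac12$. By considering degrees mod $2$, we see that $J(K)$ contains $H\times[2,8]$.

For $y\in[3,7]$, let
\[
W_y=D_2\cup J\big(H\times[1,y]\big).
\]
This set is compact, and $W_y\setminus J(H\times\{y\})$ equals the open set $\{t<8\}\setminus J(H\times[y,9])$. So $W_y$ is a domain with boundary $J(H\times\{y\})$, and $W_7$ is obtained from $W_3$ by adding a collar. Furthermore,
\[
D_2\subset W_3\subset D_4\subset W_7.
\]
Both $D_2\subset D_4$ and $W_3\subset W_7$ are homotopy equivalences, and hence so is $W_3\subset D_4$.

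Therefore $W=h_i(W_3)\subset M_i$ is homotopy equivalent to $T^j$. Its boundary $e_i(H\times\{3\})$ is a smooth hypersurface diffeomorphic to $H$. Since $J$ is homotopic to the inclusion, $\partial W\subset W$ induces an isomorphism on $\pi_1$.

If $j\geq2$, the projection of $\partial W$ onto its last circle factor extends to a map $W\to S^1$. The induced infinite cyclic cover is homotopy equivalent to $T^{j-1}$. By Theorem \ref{ThmFarrell}, we may take this map to be a fiber bundle. Its fiber has the same properties as $W$, with $j-1$ in place of $j$. Repeating this, we may assume that $j=1$.

Now apply Theorem \ref{ThmFarrell} once more, to the projection $\calT(\mu)\to S^1$. We find that $W$ fibers over $S^1$, and that the fiber is a contractible manifold $\Delta$ with $\partial\Delta=S^6$. The monodromy restricts to $\mu$ on the boundary, up to isotopy. Hence $\mu$ extends to a diffeomorphism of $\Delta$. By the h-cobordism theorem, $\Delta$ is diffeomorphic to $D^7$, which proves the claim.
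\end{proof}

\begin{lem}\label{LemConj}
No conjugate of $\phi$ or of $\tau$ extends to a diffeomorphism of $D^7$.
\end{lem}

\begin{proof}
Since $R$ extends over $D^7$, it is enough to consider conjugation by $\iota\in\Diff^+(S^6)$. First, $[\iota\phi\iota^{-1}]=[\phi]\neq0$. Next, $\iota\tau\iota^{-1}$ extends if and only if $R\iota\tau\iota^{-1}=(R\iota R)\phi\iota^{-1}$ does. The class of this map is $[\phi]-2[\iota]$. It is non-zero, because a generator of $\bbZ_{28}$ is not divisible by $2$.
\end{proof}

\section{Proofs of Theorems \ref{ThmNonneg} and \ref{ThmAll}}\label{SecProofs}

The space $Y$ from Proposition \ref{PropSmooth} is homeomorphic to the suspension $S^7$ of $S^6$. We denote the suspensions of $\phi$, $R$ and $\tau$ by the same letters. The homeomorphism $\phi$ of $Y$ is the identity on a neighborhood of a smooth closed ball $E\subset(0,2c)\times S^6$. The complement $V=Y\setminus\operatorname{int}E$ is a $7$-disk. By the Alexander trick, $\phi|_V$ is topologically isotopic to the identity relative to $\partial V$.

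\begin{proof}[Proof of Theorem \ref{ThmNonneg}]
Since $\tau$ preserves $g_{1/2}$, it acts on $Y$ as an isometric involution. Let
\[
X=\calT(\tau)\times T^{n-8},
\]
where $\calT(\tau)$ is the quotient of the metric product $\bbR\times Y$, and the torus is flat. Then $X$ has non-negative curvature. As $\tau$ is topologically isotopic to $R$, the space $X$ is homeomorphic to the product of $T^{n-8}$ with the non-orientable linear $S^7$-bundle over $S^1$.

Since $\tau^2=1$, a double cover of $X$ is the metric product $T^{n-7}\times Y$. This is the limit of the non-negatively curved manifolds $T^{n-7}\times Y_\lambda$.

Finally, the torus $\{t=0\}\subset X$ has a neighborhood as in Proposition \ref{PropObs}, with $\mu=\tau$. By Lemma \ref{LemConj}, $X$ is not smoothable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorEquiv}]
If $(M_i,\tau_i)$ converged equivariantly to $(Y,\tau)$ with a common lower curvature bound, then the quotients $\calT(\tau_i)$ of $\bbR\times M_i$ would converge to $\calT(\tau)$ with a common lower curvature bound. This contradicts the case $n=8$ above.
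\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAll}]
Let $M$ be the given manifold, and embed $S^1\times D^7\times T^{n-8}$ in a coordinate ball of $M$. Remove its interior, and glue in $\calT(\phi|_V)\times T^{n-8}$ instead. Since $\phi|_V$ is isotopic to the identity relative to the boundary, the resulting space $X$ is homeomorphic to $M$. It is a smooth manifold outside the two tori $\{t=0\}$ and $\{t=2c\}$.

Near these tori, we use the product of a flat metric on $T^{n-8}$ with
\[
dt^2+a_0(t)^2ds^2+f_0(t)^2g_s.
\]
This is well defined on the mapping torus because $g_{s+1}=\phi^*g_s$. Extend it to a Riemannian metric on the whole complement of the two tori. We have $f_0\to0$ at both ends and $a_0\geq\frac12$, so the completion of this metric is the space $X$.

Every singular point of $X$ has a representative with $s\in[\frac12,\frac32]$. For $s\in[0,2]$ we have $g_s=\gamma_{\beta(s)}$. Hence a small ball around such a point is isometric to a ball in $\hat Y\times T^{n-8}$, which is smoothable by Proposition \ref{PropSmooth}. A small ball around any other point is isometric to a ball in a closed Riemannian manifold. Therefore $X$ is an Alexandrov space, and it is locally smoothable.

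On the other hand, Proposition \ref{PropObs} applies with $\mu=\phi$. By Lemma \ref{LemConj}, $X$ is not smoothable.
\end{proof}

\begin{rmk}
We do not know whether a space with curvature at least $1$ can be locally smoothable without being smoothable. We also do not know whether the spaces in Theorems \ref{ThmNonneg} and \ref{ThmAll} are limits of manifolds of larger dimension.
\end{rmk}

\end{document}
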